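\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\swapnumbers

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Sharp bounds along a polynomial curve]{Sharp dimension bounds for the maximal function along a polynomial curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth in $d$ of the maximal function $\M_d$ along the curve $(\gamma_1t,\ldots,\gamma_dt^d)$. For every $1<p<\infty$,
$$c\,(\log d)^{1/p}\leq \|\M_d\|_{L^p(\R^d)\to L^p(\R^d)}\leq C_p\,(\log d)^{1/p}.$$
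The upper bound follows from a weak type $L\log^2L$ inequality with constant $O(\log d)$. It holds for every polynomial curve made up of $d$ monomials, whatever their degrees. The proof uses a martingale decomposition whose error is controlled by entropy.
\end{abstract}
\maketitle

\section{Introduction}
To a polynomial map $P:\R\to\R^N$ we associate the maximal function
$$\M_Pf(x)=\sup_{r>0}\frac1{2r}\int_{|t|\leq r}|f(x-P(t))|\,dt,\qquad x\in\R^N.$$
When $P(t)=(\gamma_1t,\gamma_2t^2,\ldots,\gamma_dt^d)$ with nonzero real $\gamma_j$, we call this operator $\M_d$. Parissis \cite{P} proved that its norm on $L^2(\R^d)$ is $O(\log d)$. By interpolation this gives $O((\log d)^{2/p})$ on $L^p$ for $p\geq2$, and we know of no later improvement. We find the exact order of growth for all $p$.

\begin{theorem}\label{t.main}
There are absolute constants $c,C>0$ such that, for all $d\geq2$ and $1<p<\infty$,
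$$c\,(\log d)^{1/p}\leq\|\M_d\|_{L^p(\R^d)\to L^p(\R^d)}\leq C\Bigl(\frac p{p-1}\Bigr)^3(\log d)^{1/p}.$$
\end{theorem}

In particular the $L^2$ norm is comparable to $\sqrt{\log d}$, and there is no dimension free bound for any finite $p$. For comparison, the Hilbert transform along the same curve has $L^2$ norm comparable to $\log d$, by \cite{P2}.

The upper bound is a special case of the next theorem, in which neither the degree of the curve nor the dimension of the ambient space plays a role.

\begin{theorem}\label{t.end}
Let $d\geq2$, let $a_1<\cdots<a_d$ be positive integers, and let $P(t)=z_0+t^{a_1}z_1+\cdots+t^{a_d}z_d$ with $z_0,\ldots,z_d\in\R^N$. Then, with an absolute constant $C$,
\begin{equation}\label{e.end}
|\{\M_Pf>\lambda\}|\leq C\log d\int_{\R^N}\frac{|f|}\lambda\log^2\Bigl(e+\frac{|f|}\lambda\Bigr)dx,\qquad\lambda>0,
\end{equation}
and
\begin{equation}\label{e.Lp}
\|\M_Pf\|_p\leq C\Bigl(\frac p{p-1}\Bigr)^3(\log d)^{1/p}\|f\|_p,\qquad 1<p<\infty.
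\end{equation}
\end{theorem}

The dependence on $d$ is optimal in both inequalities, already for $N=1$. We do not claim that the square of the logarithm in \eqref{e.end}, or the cube in \eqref{e.Lp}, is optimal.

The argument in \cite{P} follows Bourgain \cite{B} in comparing the averages with a semigroup on $L^2$. We take from \cite{P} the idea of grouping the coordinates into about $\log d$ dyadic blocks, and the use of a Vinogradov type sublevel set estimate for each block. The main difficulty is to reach $p<2$ without losing further powers of $\log d$. For this we replace the semigroup by a martingale which reveals the blocks one after the other. Its fine increments are estimated in $L^2$ and its coarse increments in $L^1$, a division familiar from the endpoint theory in \cite{CS} and \cite{STW}. We remove the coarse increments by dividing them out rather than by subtracting them. By a version of the chain rule for relative entropy (see \cite{CT}), the cost of doing so is additive over the blocks and telescopes over the scales.

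Section \ref{s.dil} introduces the conditional expectations adapted to the curve. In Section \ref{s.max} we prove the lower bound, construct the martingale decomposition, and reduce the upper bounds to a square function estimate. That estimate is proved in Section \ref{s.square}, together with the oscillatory integral bounds it requires.

\section{Notations}
We write $X\lesssim Y$ if $X\leq CY$ with an absolute constant $C$. Such constants never depend on $d$, on the exponents $a_j$, or on $p$. The letter $f$ is reserved for nonnegative Borel functions. Lebesgue measure is denoted by $|\cdot|$, and $y_+=\max(y,0)$. For operators, $\|T\|$ is the norm on $L^2(\R^d)$ and $[T,T']=TT'-T'T$. The Fourier transform is $\widehat F(\xi)=\int F(x)e^{-2\pi ix\cdot\xi}dx$. Finally,
$$\Phi(u)=u\log^2(e+u),\qquad u\geq0.$$

\section{Parabolic dilations and conditional expectations}\label{s.dil}
Fix positive integers $a_1<\cdots<a_d$, and note that $a_j\geq j$. Put
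$$\Gamma(t)=(t^{a_1},\ldots,t^{a_d}),\qquad \delta_rx=(r^{a_1}x_1,\ldots,r^{a_d}x_d),$$
so that $\delta_r\Gamma(t)=\Gamma(rt)$. A \emph{box of generation} $k\in\Z$ is a set $\delta_{2^k}(z+[0,1)^d)$ with $z\in\Z^d$. Any two boxes are nested or disjoint.

Let $n=\lfloor\log_2d\rfloor+1$, and divide $\{1,\ldots,d\}$ into the blocks
$$B_l=\{j\leq d:2^l\leq j<2^{l+1}\},\qquad 0\leq l<n.$$
Let $\E^{(j)}_k$ be the operator that averages, in the variable $x_j$ only, over the dyadic intervals of length $2^{ka_j}$. These operators commute, and $\E^{(j)}_k\E^{(j)}_{k'}=\E^{(j)}_{\max(k,k')}$. For $k\in\Z$, $0\leq l<n$ and integers $s\geq0$ we define
\begin{align*}
&U_{k,l}=\prod_{j\in B_l}\E^{(j)}_k,\qquad E_{k,l}=\prod_{2^l\leq j\leq d}\E^{(j)}_k,\qquad E_{k,n}=I,\\
&E^s_{k,l}=U_{k-s,l}\,E_{k,l+1},\qquad \Delta^s_{k,l}=E^{s+1}_{k,l}-E^s_{k,l}.
\end{align*}
Thus $E_{k,0}$ averages over the boxes of generation $k$. The operator $E^s_{k,l}$ leaves the blocks before $B_l$ untouched, averages $B_l$ at generation $k-s$, and averages the later blocks at generation $k$.

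The operators $U_{k,l}$, $E_{k,l}$ and $E^s_{k,l}$ are conditional expectations, and hence orthogonal projections on $L^2$. For two such operators we write $E\leq E'$ if $EE'=E$, and we call a function $w$ \emph{$E$-measurable} if $Ew=w$.

\begin{proposition}\label{p.filt}
The following hold.
\begin{enumerate}
\item[(i)] $E_{k,l}=E^0_{k,l}\leq E^1_{k,l}\leq\cdots\leq E_{k,l+1}$, and $E^s_{k,l}\to E_{k,l+1}$ strongly on $L^2$ as $s\to\infty$.
\item[(ii)] $E^s_{k,l}\leq E_{k-s,l}$.
\item[(iii)] For fixed $k$, the $\Delta^s_{k,l}$ are mutually orthogonal projections as $(l,s)$ varies. For fixed $(l,s)$, they are mutually orthogonal as $k$ varies.
\item[(iv)] If $w$ is bounded and $E^S_{k,l}$-measurable, then multiplication by $w$ commutes with $\Delta^s_{k,l}$ for all $s\geq S$.
\end{enumerate}
\end{proposition}
\begin{proof}
The inequalities in (i) and (ii) are checked one coordinate at a time, and $U_{k-s,l}\to I$ strongly as $s\to\infty$. Part (iv) and the first half of (iii) follow from (i). For the second half of (iii), write $\Delta^s_{k,l}=(U_{k-s-1,l}-U_{k-s,l})E_{k,l+1}$ and note that the first factors are martingale differences in $k$.
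\end{proof}

We also need to know how these operators interact with small translations. Let $\tau^{(j)}_u$ denote translation by $u$ in the variable $x_j$.

\begin{lemma}\label{l.trans}
For $|u|\leq1$,
$$\|(\tau^{(j)}_u-I)\E^{(j)}_0\|\leq2|u|^{1/2},\qquad\|[\tau^{(j)}_u,\E^{(j)}_0]\|\leq4|u|^{1/2}.$$
\end{lemma}
\begin{proof}
It suffices to work in one variable, so we drop the indices. If $F=F_i$ on $[i,i+1)$ for each $i\in\Z$, then
$$\|\tau_uF-F\|_2^2=|u|\sum_i|F_i-F_{i-1}|^2\leq4|u|\,\|F\|_2^2.$$
This is the first bound. It implies $\|(I-\E)\tau_{\pm u}\E\|\leq2|u|^{1/2}$. The second bound follows because $[\tau_u,\E]=(I-\E)\tau_u\E-((I-\E)\tau_{-u}\E)^*$.
\end{proof}

\section{The maximal function along a polynomial curve and a related martingale}\label{s.max}

\subsection{The maximal function along a polynomial curve}
For a fixed curve, the boundedness of $\M_P$ on $L^p$, $p>1$, is classical; see \cite{SW}, \cite{DR} and \cite[Chapter XI]{S}. When $N=1$, Carbery, Ricci and Wright \cite{CRW} proved a weak type $(1,1)$ bound depending only on the degree. For the parabola, Seeger, Tao and Wright \cite{STW} proved a weak type $L\log\log L$ inequality, which for that curve is stronger than \eqref{e.end}. A recent preprint \cite{HSZ} shows that the Hilbert transform along the parabola is not of weak type $(1,1)$. Bounds that depend on the number of monomials and not on the degree were obtained by Guo \cite{G}, for Hilbert transforms on $L^2$.

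We begin with the standard transference argument, which goes back to Calder\'on \cite{Ca}. It will be used for both the upper and the lower bound.

\begin{lemma}\label{l.transfer}
Let $P:\R\to\R^d$ be a polynomial map, and let $\widetilde P=z+LP$, where $L:\R^d\to\R^N$ is linear and $z\in\R^N$. Let $\Psi\geq0$ be continuous with $\Psi(0)=0$. If $|\{\M_Pf>1\}|\leq\int\Psi(f)$ for all $f$ on $\R^d$, then $|\{\M_{\widetilde P}f>1\}|\leq\int\Psi(f)$ for all $f$ on $\R^N$.
\end{lemma}
\begin{proof}
By translation we may take $z=0$. Let $\M'$ be $\M_{\widetilde P}$ with the supremum restricted to $r\leq r_0$, and let $\rho=\max_{|t|\leq r_0}|P(t)|$. For $x\in\R^N$ and $R>0$ put $f_x(y)=f(x+Ly)\one_{\{|y|\leq R+\rho\}}$. If $|y|\leq R$, then $\M'f(x+Ly)\leq\M_Pf_x(y)$. Hence
$$|\{y:|y|\leq R,\ \M'f(x+Ly)>1\}|\leq\int_{|y|\leq R+\rho}\Psi(f(x+Ly))\,dy.$$
Integration in $x$ gives $R^d|\{\M'f>1\}|\leq(R+\rho)^d\int\Psi(f)$. Now let $R\to\infty$ and then $r_0\to\infty$.
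\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t.main}]
Consider the polynomial $q(t)=\sum_{i=1}^d(1-t)^i/i$. For $1/d\leq t\leq1$,
$$0\leq\log\frac1t-q(t)=\sum_{i>d}\frac{(1-t)^i}i\leq\frac1{dt}\leq1.$$
Let $0\leq x\leq\log(2d/3)$ and $r=e^{-x}$. Every $t\in[2r/3,r]$ lies in $[1/d,1]$ and satisfies $x\leq\log(1/t)\leq x+\log(3/2)$. Therefore $|x-q(t)|\leq1$ for these $t$. With $f=7\cdot\one_{[-1,1]}$ we get $\M_qf(x)\geq7/6$, and so
\begin{equation}\label{e.lower}
|\{x\in\R:\M_qf(x)>1\}|\geq\log(2d/3)\geq\tfrac13\log d.
\end{equation}
Let $K$ be the norm of $\M_d$ on $L^p$. Since $q$ is an affine image of $(\gamma_1t,\ldots,\gamma_dt^d)$, Lemma \ref{l.transfer} applies with $\Psi(u)=K^pu^p$. It gives $\frac13\log d\leq2\cdot7^pK^p$, whence $K\geq\frac1{42}(\log d)^{1/p}$.
\end{proof}

Inequality \eqref{e.lower} also proves the optimality claimed after Theorem \ref{t.end}.

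We turn to the upper bounds. Define
$$A_kF(x)=2^{1-k}\int_0^{2^{k-1}}F(x-\Gamma(t))\,dt,\qquad A_*f=\sup_{k\in\Z}A_kf.$$
The upper limit is chosen so that the $j$-th coordinate of $\Gamma(t)$ is at most $2^{-j}$ times the $j$-th side of a box of generation $k$. We claim that all the upper bounds follow from
\begin{equation}\label{e.goal}
|\{A_*f>7\}|\lesssim n\int_{\R^d}\Phi(f).
\end{equation}

Indeed, $\Gamma(-t)=J\Gamma(t)$ with $J=\operatorname{diag}((-1)^{a_j})$. Given $r$, choose $k$ with $2^{k-2}<r\leq2^{k-1}$. This shows that $\M_\Gamma f\leq A_*f+(A_*(f\circ J))\circ J$. Since $n\lesssim\log d$ and $\Phi(14u)\lesssim\Phi(u)$, inequality \eqref{e.goal} and homogeneity give \eqref{e.end} for $P=\Gamma$. Lemma \ref{l.transfer} extends it to every $P$ in Theorem \ref{t.end}.

Next, $\{\M_Pf>2\lambda\}\subset\{\M_P(f\one_{\{f>\lambda\}})>\lambda\}$. By \eqref{e.end} and Fubini's theorem,
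\begin{align*}
\|\M_Pf\|_p^p&\lesssim2^pp\log d\int_0^\infty\lambda^{p-1}\int_{\{f>\lambda\}}\Phi(f/\lambda)\,dx\,d\lambda\\
&=2^pp\log d\ \|f\|_p^p\int_1^\infty\frac{\log^2(e+u)}{u^p}\,du
\lesssim2^p\Bigl(\frac p{p-1}\Bigr)^3\log d\ \|f\|_p^p.
\end{align*}
This proves \eqref{e.Lp}, and with it the upper bound in Theorem \ref{t.main}. It remains to establish \eqref{e.goal}.

\subsection{A related martingale}
We compare $A_kf$ with $A_kE_{k,0}f$. The latter averages satisfy a weak type inequality with an absolute constant.

\begin{lemma}\label{l.weak}
For $f\in L^1(\R^d)$ we have $|\{\sup_kA_kE_{k,0}f>1\}|\leq e\|f\|_1$.
\end{lemma}
\begin{proof}
Consider the maximal boxes $Q$ on which the mean of $f$ exceeds $1$. They are disjoint and $\sum|Q|\leq\|f\|_1$. If such a box has generation $k'$, put $Q^*=Q+\prod_j[0,2^{(k'-1)a_j}]$. Then
$$|Q^*|=|Q|\prod_j(1+2^{-a_j})\leq e|Q|.$$
If $A_kE_{k,0}f(x)>1$, then $E_{k,0}f(x-\Gamma(t))>1$ for some $0\leq t\leq2^{k-1}$. So $x-\Gamma(t)$ lies in a maximal box $Q$ of generation $k'\geq k$, and $x\in Q^*$.
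\end{proof}

Now fix an integer $S\geq1$. For each $k$, Proposition \ref{p.filt} provides the filtration
$$E_{k,0}\leq E^S_{k,0}\leq E_{k,1}\leq E^S_{k,1}\leq\cdots\leq E^S_{k,n-1}\leq E_{k,n}=I.$$
We call the steps from $E_{k,l}$ to $E^S_{k,l}$ \emph{coarse}, and the steps from $E^S_{k,l}$ to $E_{k,l+1}$ \emph{fine}. A family $(w_{k,l})_{k\in\Z,\,0\leq l<n}$ is \emph{admissible} if $0\leq w_{k,l}\leq1$ and $w_{k,l}$ is $E^S_{k,l}$-measurable. Such a family defines the martingale transforms
\begin{equation}\label{e.G}
G_k=\sum_{l=0}^{n-1}w_{k,l}\,(E_{k,l+1}f-E^S_{k,l}f),
\end{equation}
which contain only fine increments. The following lemma is the central step of the proof.

\begin{lemma}\label{l.core}
Let $f\in L^1\cap L^\infty$ and $S\geq1$. There are an admissible family $(w_{k,l})$ and functions $b_k\geq0$ such that
\begin{equation}\label{e.major}
f\leq1+2E_{k,0}f+2G_k+b_k\qquad\text{for every }k\in\Z,
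\end{equation}
and
\begin{equation}\label{e.bad}
\sum_{k\in\Z}\|b_k\|_1\leq6nS\int f\log(1+f).
\end{equation}
\end{lemma}
\begin{proof}
Fix $k$, and write $u_l=1+E_{k,l}f$ and $v_l=1+E^S_{k,l}f$. In particular $u_n=1+f$. Define $w_l=w_{k,l}$ recursively by
$$w_{-1}=1,\qquad w_l=\min\Bigl(1,\frac{w_{l-1}u_l}{v_l}\Bigr),\quad0\leq l<n.$$
By induction, $w_l$ is $E^S_{k,l}$-measurable, and hence $E_{k,l+1}$-measurable. So the family is admissible. Since $f$ is bounded, all the functions $u_l,v_l,w_l$ are bounded above and bounded away from $0$.

From $w_lv_l\leq w_{l-1}u_l$ we get $w_lu_{l+1}\leq w_{l-1}u_l+w_l(u_{l+1}-v_l)$. Summing in $l$ gives
$$w_{n-1}(1+f)\leq1+E_{k,0}f+G_k.$$
Put $b_k=(1+f)\one_{\{w_{n-1}<1/2\}}$. Then $1+f\leq2w_{n-1}(1+f)+b_k$, and \eqref{e.major} follows.

To estimate $b_k$ we use the functions
$$\psi(w)=w-1-\log w\quad(w>0),\qquad\eta(y)=(1+y)\log(1+y)-y\quad(y\geq0).$$
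We have $\psi\geq0$ and $\psi(1)=0$, so $\psi(\min(1,w))\leq\psi(w)$. Also $\psi(w)\geq\log2-\frac12>\frac16$ for $w\leq\frac12$. The function $\eta$ is convex, and $0\leq\eta(y)\leq y\log(1+y)$.

Let $Q$ be a box of generation $k$. Its indicator is measurable for every member of the filtration. Since $E^S_{k,l}u_{l+1}=v_l$,
\begin{align*}
\int_Qu_{l+1}\psi(w_l)&=\int_Qv_l\psi(w_l)\leq\int_Qv_l\,\psi\Bigl(\frac{w_{l-1}u_l}{v_l}\Bigr)\\
&=\int_Q\bigl(w_{l-1}u_l-v_l-v_l\log(w_{l-1}u_l)+v_l\log v_l\bigr).
\end{align*}
Now $w_{l-1}u_l$ is $E_{k,l}$-measurable and $E_{k,l}v_l=u_l$. We may therefore replace $v_l$ by $u_l$ in the second and third terms. The last integral becomes
$$\int_Qu_l\psi(w_{l-1})+\int_Q(v_l\log v_l-u_l\log u_l).$$
Using $\int_Qv_l=\int_Qu_l$ once more, we obtain
$$\int_Qu_{l+1}\psi(w_l)\leq\int_Qu_l\psi(w_{l-1})+\int_Q\eta(E^S_{k,l}f)-\int_Q\eta(E_{k,l}f).$$

Set $h_l(k)=\int_{\R^d}\eta(E_{k,l}f)$. By Jensen's inequality, $h_l$ is nonincreasing in $k$ and $0\leq h_l\leq\int\eta(f)<\infty$. Jensen's inequality and Proposition \ref{p.filt}(ii) also give $\int\eta(E^S_{k,l}f)\leq h_l(k-S)$. We sum the previous display over $l$, recalling that $\psi(w_{-1})=0$, and then over $Q$. The result is
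$$\frac16\|b_k\|_1\leq\int(1+f)\psi(w_{n-1})\leq\sum_{l=0}^{n-1}\bigl(h_l(k-S)-h_l(k)\bigr).$$
For each $l$ the sum over $k$ telescopes:
$$\sum_{k\in\Z}\bigl(h_l(k-S)-h_l(k)\bigr)=S\sum_{k\in\Z}\bigl(h_l(k-1)-h_l(k)\bigr)\leq S\int\eta(f).$$
This proves \eqref{e.bad}.
\end{proof}

The functions $G_k$ are handled by the following estimate, which we prove in the next section.

\begin{theorem}\label{t.square}
Let $f\in L^2(\R^d)$ and $S\geq1$. For every admissible family, the functions \eqref{e.G} satisfy
$$\Bigl\|\Bigl(\sum_{k\in\Z}|A_kG_k|^2\Bigr)^{1/2}\Bigr\|_2\lesssim\sqrt n\ 2^{-S/72}\,\|f\|_2.$$
\end{theorem}

\begin{proof}[Proof of \eqref{e.goal}, assuming Theorem \ref{t.square}]
For $f\in L^1\cap L^\infty$ and $\lambda>0$ put
$$\mathcal R_\lambda f=\sum_{k\in\Z}(A_kf-2A_kE_{k,0}f-2\lambda)_+.$$
Apply the positive operator $A_k$ to \eqref{e.major} and use $2y\leq1+y^2$. This gives $\mathcal R_1f\leq\sum_k(A_kb_k+|A_kG_k|^2)$ almost everywhere. We also have $\|A_kb_k\|_1=\|b_k\|_1$ and $\mathcal R_\lambda f=\lambda\mathcal R_1(f/\lambda)$. Hence \eqref{e.bad} and Theorem \ref{t.square} show that, for every integer $S\geq1$,
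\begin{equation}\label{e.R}
\|\mathcal R_\lambda f\|_1\lesssim n\int f\Bigl(S\log\Bigl(1+\frac f\lambda\Bigr)+2^{-S/36}\frac f\lambda\Bigr).
\end{equation}

Now let $f$ be any function with $\int\Phi(f)<\infty$; in particular $f\in L^1$. For $m\geq1$ set
$$X_m=\{2^{2^{m-1}}<f\leq2^{2^m}\},\qquad f_m=f\one_{X_m},\qquad\lambda_m=2^{-m},\qquad S_m=72\cdot2^m.$$
On $X_m$ we have $S_m\lesssim\log f$ and $f/\lambda_m\leq f^2\leq2^{S_m/36}$. So \eqref{e.R} gives $\|\mathcal R_{\lambda_m}f_m\|_1\lesssim n\int_{X_m}\Phi(f)$. The function $\mathcal R=\sum_m\mathcal R_{\lambda_m}f_m$ therefore satisfies $\|\mathcal R\|_1\lesssim n\int\Phi(f)$.

Since $f\leq2+\sum_mf_m$, $\sum_mf_m\leq f$ and $\sum_m\lambda_m=1$,
$$A_kf\leq4+2A_kE_{k,0}f+\mathcal R\qquad\text{for all }k.$$
Thus $\{A_*f>7\}\subset\{\sup_kA_kE_{k,0}f>1\}\cup\{\mathcal R>1\}$. Lemma \ref{l.weak} and Chebyshev's inequality complete the proof.
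\end{proof}

\section{The square function estimate}\label{s.square}

\subsection{Oscillatory integral estimates}
The sublevel set lemma of Vinogradov used in \cite{P} has the reciprocal of the degree as its exponent. We need a version whose exponent involves only the number of terms and the degree of one chosen term. The proof is the usual one by Lagrange interpolation, combined with the fact underlying Descartes' rule of signs (see \cite[Part V, Chapter 1]{PS}):
\begin{quote}
If $R\neq0$ is a real polynomial and $t_0>0$, then the coefficient sequence of $(t-t_0)R(t)$ has at least one more sign change than that of $R$.
\end{quote}
In particular, a nonzero polynomial with at most $m$ terms has at most $m-1$ positive zeros.

\begin{lemma}\label{l.sublevel}
Let $q(t)=\sum_{i=1}^mc_it^{\beta_i}$, where the $c_i$ are real and the $\beta_i$ are distinct nonnegative integers. If $c_j\neq0$ and $\varepsilon>0$, then
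$$|\{t\in[0,1]:|q(t)|\leq\varepsilon\}|\leq8e\Bigl(\frac\varepsilon{|c_j|}\Bigr)^{1/(\beta_j+m)}.$$
\end{lemma}
\begin{proof}
Call the set $Z$, and suppose that $\mu=|Z|>0$. For $1\leq i\leq m$ let $t_i$ be the least $t$ with $|Z\cap[0,t]|=\mu(m+i)/(2m)$. As $Z$ is closed, $t_i\in Z$. Moreover $t_i\geq\mu/2$ and $|t_i-t_{i'}|\geq|i-i'|\mu/(2m)$. With $W_i(t)=\prod_{i'\neq i}(t-t_{i'})$ it follows that
\begin{equation}\label{e.W}
\sum_{i=1}^m\frac1{|W_i(t_i)|}\leq\sum_{i=1}^m\frac{(2m/\mu)^{m-1}}{(i-1)!\,(m-i)!}=\frac{(4m/\mu)^{m-1}}{(m-1)!}\leq e^m\Bigl(\frac4\mu\Bigr)^{m-1}.
\end{equation}

Let $V$ be the real span of $t^{\beta_1},\ldots,t^{\beta_m}$. No nonzero element of $V$ vanishes at all the $t_i$. So there are $L_i\in V$ with $L_i(t_i)=1$ and $L_i(t_{i'})=0$ for $i'\neq i$, and we have $q=\sum_iq(t_i)L_i$.

Factor $L_i=W_iR_i$. The coefficients of $L_i$ have at most $m-1$ sign changes, and each of the $m-1$ factors of $W_i$ adds at least one. Hence the coefficients of $R_i(t)=\sum_\nu r_\nu t^\nu$ have no sign change. Consequently $|r_\nu|t_i^\nu\leq|R_i(t_i)|=1/|W_i(t_i)|$, and so
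$$|r_\nu|\leq\frac{(2/\mu)^{\beta_j}}{|W_i(t_i)|}\qquad\text{for }\nu\leq\beta_j.$$
The absolute values of the coefficients of $W_i$ add up to at most $2^{m-1}$. The coefficient of $t^{\beta_j}$ in $L_i$ is therefore at most $2^{m-1}(2/\mu)^{\beta_j}/|W_i(t_i)|$ in absolute value. By \eqref{e.W} and $\mu\leq1$,
$$|c_j|\leq\varepsilon\,2^{m-1}\Bigl(\frac2\mu\Bigr)^{\beta_j}e^m\Bigl(\frac4\mu\Bigr)^{m-1}\leq\varepsilon\Bigl(\frac{8e}\mu\Bigr)^{\beta_j+m},$$
which is the claim.
\end{proof}

\begin{lemma}\label{l.osc}
Let $\phi(t)=\sum_{i=1}^m\xi_it^{a_i}$ with real $\xi_i$. Suppose that an index $j\leq m$ satisfies $m\leq2a_j$ and $|\xi_j|\geq1$. Then
$$\sup_{0\leq b\leq1}\Bigl|\int_0^be^{-2\pi i\phi(t)}dt\Bigr|\lesssim|\xi_j|^{-1/(6a_j)}.$$
\end{lemma}
\begin{proof}
Put $\varepsilon=m|\xi_j|^{1/2}$. The coefficient of $t^{a_j-1}$ in $\phi'$ is $a_j\xi_j$. Lemma \ref{l.sublevel} gives
$$|\{t\in[0,1]:|\phi'(t)|\leq\varepsilon\}|\leq8e\bigl(2|\xi_j|^{-1/2}\bigr)^{1/(a_j-1+m)}\lesssim|\xi_j|^{-1/(6a_j)}.$$
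The polynomial $\phi''$ either vanishes identically or has at most $m-1$ positive zeros. So $\{t\in[0,b]:|\phi'(t)|>\varepsilon\}$ is a union of at most $2m$ intervals on which $\phi'$ is monotonic. By van der Corput's first derivative test, each of them contributes $O(1/\varepsilon)$ to the integral. Their total contribution is $O(|\xi_j|^{-1/2})$.
\end{proof}

\subsection{Averages of martingale differences}
We first treat a single block.

\begin{lemma}\label{l.block}
For $0\leq l<n$ and $s\geq1$ we have $\|A_0\Delta^s_{0,l}\|\lesssim2^{-s/36}$.
\end{lemma}
\begin{proof}
Let $F$ be in the range of $\Delta^s_{0,l}$, with $\|F\|_2=1$. Then $U_{-s,l}F=0$, and $\E^{(j)}_0F=F$ for all $j\geq2^{l+1}$. The operator $A_0$ has the multiplier
$$\sigma(\xi)=2\int_0^{1/2}e^{-2\pi i\xi\cdot\Gamma(t)}dt,\qquad|\sigma|\leq1.$$
With $K=2^{s/18}$, define
\begin{align*}
\Omega_1&=\{\xi:|\xi_j|\leq2^{sa_j/2}\text{ for all }j\in B_l\},\\
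\Omega_2&=\{\xi:|\xi_j|>2^{j/2}K\text{ for some }j\geq2^{l+1}\}.
\end{align*}
We show that $\widehat F$ is small on these two sets and that $\sigma$ is small elsewhere.

Define $H$ by $\widehat H=\one_{\Omega_1}\widehat F$. By Poincar\'e's inequality on intervals and Plancherel's theorem,
\begin{align*}
\|H-U_{-s,l}H\|_2&\leq\sum_{j\in B_l}\|H-\E^{(j)}_{-s}H\|_2\leq\sum_{j\in B_l}2^{-sa_j}\|\partial_jH\|_2\\
&\leq2\pi\sum_{j\in B_l}2^{-sa_j/2}\|H\|_2\lesssim2^{-s/2}\|H\|_2.
\end{align*}
Since $\|H\|_2^2=\langle F,H\rangle=\langle F,H-U_{-s,l}H\rangle$, we conclude that
\begin{equation}\label{e.O1}
\|\one_{\Omega_1}\widehat F\|_2\lesssim2^{-s/2}.
\end{equation}

Next let $j\geq2^{l+1}$ and $R\geq1$. For $|\xi_j|>R$ we have
$$R\int_0^{1/R}|e^{-2\pi iu\xi_j}-1|^2du=2-2\,\frac{\sin(2\pi\xi_j/R)}{2\pi\xi_j/R}\geq1.$$
Together with Lemma \ref{l.trans}, this gives
$$\int_{|\xi_j|>R}|\widehat F|^2\leq R\int_0^{1/R}\|\tau^{(j)}_uF-F\|_2^2\,du\leq\frac2R.$$
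Taking $R=2^{j/2}K$ and summing in $j$, we obtain
\begin{equation}\label{e.O2}
\|\one_{\Omega_2}\widehat F\|_2\lesssim K^{-1/2}=2^{-s/36}.
\end{equation}

Finally let $\xi\notin\Omega_1\cup\Omega_2$ and $m=\max B_l$. Write $\xi\cdot\Gamma(t)=\phi(t)+\theta(t)$, where $\phi$ consists of the first $m$ terms. Some $j\in B_l$ has $|\xi_j|>2^{sa_j/2}$, and for this index $m<2j\leq2a_j$. By Lemma \ref{l.osc}, the primitive $\int_0^be^{-2\pi i\phi}$ is $O(2^{-s/12})$ for $0\leq b\leq1$. On the other hand,
$$\int_0^{1/2}|\theta'(t)|\,dt\leq\sum_{i>m}|\xi_i|2^{-a_i}\leq K\sum_{i>m}2^{-i/2}\lesssim K.$$
An integration by parts now yields $|\sigma(\xi)|\lesssim2^{-s/12}K=2^{-s/36}$. Combining this with \eqref{e.O1} and \eqref{e.O2}, we get $\|\sigma\widehat F\|_2\lesssim2^{-s/36}$.
\end{proof}

Summing this estimate over the blocks by the Cauchy--Schwarz inequality would cost a factor $\sqrt n$. The loss can be avoided because $A_0$ almost commutes with the projections $E_{0,l}$.

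\begin{lemma}\label{l.all}
For $k\in\Z$ and $s\geq1$,
$$\Bigl\|A_k\sum_{l=0}^{n-1}\Delta^s_{k,l}\Bigr\|\lesssim2^{-s/72}.$$
\end{lemma}
\begin{proof}
Conjugating by the dilation $\delta_{2^k}$, we may assume that $k=0$. Write $\Delta_l=\Delta^s_{0,l}$ and $\Pi_l=E_{0,l+1}-E_{0,l}$. The $\Pi_l$ are mutually orthogonal projections, and $\Pi_l\Delta_l=\Delta_l$. We split
$$A_0\sum_l\Delta_l=\sum_l\Pi_lA_0\Delta_l+\sum_l(I-\Pi_l)A_0\Delta_l.$$
For the first sum, orthogonality and Lemma \ref{l.block} give
$$\Bigl\|\sum_l\Pi_lA_0\Delta_lF\Bigr\|_2^2\leq\sum_l\|A_0\Delta_lF\|_2^2\lesssim2^{-s/18}\sum_l\|\Delta_lF\|_2^2\leq2^{-s/18}\|F\|_2^2.$$

For the second sum, recall that $A_0$ is an average of translations by vectors $\Gamma(t)$ with $0\leq t^{a_j}\leq2^{-j}$. Translations in the other variables commute with $\E^{(j)}_0$, so Lemma \ref{l.trans} gives $\|[A_0,\E^{(j)}_0]\|\leq4\cdot2^{-j/2}$. By the product rule for commutators,
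$$\|[A_0,E_{0,l}]\|\leq4\sum_{j\geq2^l}2^{-j/2}\lesssim2^{-l/2},\qquad0\leq l\leq n.$$
Hence $(I-\Pi_l)A_0\Delta_l=(I-\Pi_l)[A_0,\Pi_l]\Delta_l$ has norm $O(2^{-l/2})$. By Lemma \ref{l.block} its norm is also $O(2^{-s/36})$. The geometric mean of the two bounds is $O(2^{-l/4}2^{-s/72})$, and this is summable in $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.square}]
By Proposition \ref{p.filt}(i) we have, with convergence in $L^2$,
$$G_k=\sum_{s\geq S}G^s_k,\qquad G^s_k=\sum_{l=0}^{n-1}w_{k,l}\,\Delta^s_{k,l}f.$$
By Proposition \ref{p.filt}(iv), the term $w_{k,l}\Delta^s_{k,l}f$ lies in the range of $\Delta^s_{k,l}$. So these terms are orthogonal in $l$, and $G^s_k$ is fixed by the projection $\sum_l\Delta^s_{k,l}$. Lemma \ref{l.all} and $0\leq w_{k,l}\leq1$ give
$$\|A_kG^s_k\|_2^2\lesssim2^{-s/36}\|G^s_k\|_2^2\leq2^{-s/36}\sum_{l=0}^{n-1}\|\Delta^s_{k,l}f\|_2^2.$$
For each $l$ and $s$, Proposition \ref{p.filt}(iii) gives $\sum_k\|\Delta^s_{k,l}f\|_2^2\leq\|f\|_2^2$. By Minkowski's inequality,
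$$\Bigl(\sum_k\|A_kG_k\|_2^2\Bigr)^{1/2}\lesssim\sum_{s\geq S}2^{-s/72}\sqrt n\,\|f\|_2\lesssim\sqrt n\ 2^{-S/72}\|f\|_2.$$
This proves Theorem \ref{t.square}, and with it Theorems \ref{t.end} and \ref{t.main}.
\end{proof}

\end{document}
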